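\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,booktabs,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Div}{\operatorname{div}}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\begin{document}
\title[Volume entropy and scalar curvature]
{Volume Entropy and Scalar Curvature\\ under a Universal Ricci Bound}
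\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that there is a universal constant $\eps_0>0$ such that every
closed Riemannian three-manifold with $\Sc_g\geq-6$ and
$\Ric_g\geq-(2+\eps_0)g$ has volume entropy at most $2$. Equality holds
only for hyperbolic metrics. This entropy analogue of Bray's football
theorem answers a question of Kazaras--Song--Xu. Nothing is assumed about
the topology, diameter, volume, or upper curvature bounds. We also show
that the corresponding bound on volume growth fails for Cartan--Hadamard
three-manifolds with arbitrarily pinched curvature.
\end{abstract}
\maketitle

\section{Introduction}
For a closed connected Riemannian manifold $(M^n,g)$ with universal cover
$X$, the volume entropy is
\[
 h(g)=\lim_{R\to\infty}\frac1R\log\Vol B_X(x,R).
\]
If $\Ric_g\geq-(n-1)g$, volume comparison shows that $h(g)\leq n-1$.
Ledrappier--Wang proved that only hyperbolic metrics, those of constant
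curvature $-1$, attain this value (see \cite[Theorem~2]{LW}).
Agol--Storm--Thurston conjectured that in dimension three scalar
curvature suffices (see \cite[Conjecture~12.2]{AST}):
\begin{equation}\label{eq:AST}
 \Sc_g\geq-6\quad\Longrightarrow\quad h(g)\leq2.
\end{equation}
Their aim was to deduce Perelman's volume comparison for hyperbolic
three-manifolds from the entropy inequality of Besson--Courtois--Gallot
(see \cite{BCG}). The weaker bound $\lambda_1(X)\leq1$ for the bottom of
the spectrum holds under topological hypotheses (see \cite{Dav} and
\cite{MW}).

Kazaras--Song--Xu showed that \eqref{eq:AST} fails on every closed
hyperbolic three-manifold (see \cite{KSX}). Their examples have very
negative Ricci curvature in thin tubes, and they asked whether
\eqref{eq:AST} survives under additional hypotheses. One of their
questions was local. Wang--Zhu answered it by computing the constrained
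Hessian of the entropy: each closed hyperbolic three-manifold has a
$C^\infty$ neighborhood in which \eqref{eq:AST} holds
(see \cite[Corollary~1.5]{WZ}). Another question is global. It is modeled
on Bray's football theorem, in which a non-sharp Ricci bound allows a
sharp volume comparison for scalar curvature (see \cite{Bray}).

\begin{question}[Kazaras--Song--Xu]\label{q:KSX}
Is there a constant $A>1$ such that \eqref{eq:AST} holds for all closed
three-manifolds with $\Ric_g\geq-2Ag$?
\end{question}

We prove that the answer is yes.

\begin{theorem}\label{thm:main}
There is a universal constant $\eps_0>0$ with the following property.
If $(M^3,g)$ is closed and connected, and
\[
 \Sc_g\geq-6,\qquad \Ric_g\geq-(2+\eps_0)g,
\]
then $h(g)\leq2$. Equality holds if and only if $g$ is hyperbolic.
\end{theorem}

The theorem contains the local bound of Wang--Zhu, and shows that it holds
on a $C^2$ neighborhood whose size is the same for all closed hyperbolic
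three-manifolds. In nonpositive curvature, $h(g)$ is the topological
entropy of the geodesic flow (see \cite{Man}), which gives the following
consequence.

\begin{corollary}\label{cor:negative}
Let $(M^3,g)$ be closed and connected, with
$-1-\eps_0/2\leq\sec_g\leq0$ and $\Sc_g\geq-6$. Then its geodesic flow has
topological entropy at most $2$, with equality only if $g$ is hyperbolic.
\end{corollary}

Lowe asked whether \eqref{eq:AST} holds for all negatively curved metrics
(see \cite{KSX}). Corollary~\ref{cor:negative} settles only the pinched
case of that question, and we do not compute a value of $\eps_0$.

The Ricci hypothesis in Theorem~\ref{thm:main} cannot be omitted, by
\cite{KSX}. The analogous statement is false in every dimension $n\geq4$,
by \cite[Corollary~1.6]{WZ}. Compactness is also essential, so no
comparison argument that uses only the curvature bounds on $X$ can prove
the theorem.

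\begin{proposition}\label{prop:example}
For every $\eta>0$ there is a complete metric on $\mathbb R^3$ with
$|\sec+1|\leq\eta$, $\Sc\geq-6$, and
$\liminf_{R\to\infty}R^{-1}\log\Vol B(x,R)>2$.
\end{proposition}

Under a diameter bound, almost maximal entropy forces Gromov--Hausdorff
closeness to a hyperbolic manifold (see \cite{CRX}). We have no diameter
bound, parts of $M$ may be collapsed or far from hyperbolic, and the
curvature is not bounded above. The proof therefore uses no reference
metric. We work with the Patterson--Sullivan measure on horofunctions
constructed in \cite{LW}, and smooth each horofunction by a resolvent.
Where a smoothed horofunction is far from the hyperbolic model, Laplacian
comparison gives a gain much larger than $\eps_0$. Where it is close to
the model, we use the level-set form of the Bochner formula due to Stern
(see \cite{Ste}), as Munteanu--Wang did for the bottom of the spectrum.
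Gauss--Bonnet arguments on spheres and horospheres were applied to entropy
earlier by Knieper (see \cite{Kni}) and in an unpublished note of Agol
described in \cite{KSX}. The resulting quadratic expression has no sign
for a single horofunction. The main point is that it becomes positive
definite after averaging over horofunctions.

Section~\ref{sec:energy} introduces the smoothing and an associated
energy, and Section~\ref{sec:good} constructs a cutoff between the two
regions. Section~\ref{sec:gauss} estimates the total Gauss curvature of
the level sets. Sections~\ref{sec:integral}--\ref{sec:form} derive the
quadratic form and prove its positivity. Section~\ref{sec:proof} proves
Theorem~\ref{thm:main}, and Section~\ref{sec:example} proves
Proposition~\ref{prop:example}.

\section{Smoothed horofunctions and their energy}\label{sec:energy}

Until the end of Section~\ref{sec:proof}, $M=X/\Gamma$ is a closed
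three-manifold with
\begin{equation}\label{eq:standing}
 \Sc\geq-6,\qquad\Ric\geq-(2+\eps)g,\qquad h:=h(g)\geq2,
\end{equation}
where $0<\eps\leq1$ is small. Volume comparison gives $h\leq2+\eps$. Our
sign convention is $\Delta=\tr\Hess$. The letters $c,C$ and the symbol
$\lesssim$ refer to positive constants independent of $M$, of $\eps$, and
of the parameter $\kappa$ introduced below.

Put $Z=\Ric+2g$, so that $Z\geq-\eps g$ and $\tr Z\geq0$. Let $Z_\pm$ be
its positive and negative parts, and choose a function $0\leq\theta\leq1$
with $\theta\tr Z_+=\tr Z_-$. Then $Z_1=\theta Z_+-Z_-$ and
$Z_2=(1-\theta)Z_+$ satisfy
\[
 Z=Z_1+Z_2,\qquad\tr Z_1=0,\qquad|Z_1|\lesssim\eps,\qquad Z_2\geq0.
\]
These two tensors will never be differentiated.

Since $\Ric\geq-3g$, balls of bounded radius in $X$ satisfy uniform
doubling, Poincar\'e, and three-dimensional Sobolev inequalities for
normalized volume (see \cite{SC}). They also carry cutoff functions with
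bounded gradient and Laplacian (see \cite{CC1}). Moser iteration gives the
following estimates, in which $V$ and $q$ are bounded and constants may
depend on $R$. If $y>0$ and $\Delta y+V\cdot\nabla y\leq Cy$ on $B(x,4R)$,
then
\begin{equation}\label{eq:harnack}
 \Bigl(\avg_{B(x,R)}y^2\Bigr)^{1/2}+\avg_{B(x,R)}|\nabla y|
 \lesssim\inf_{B(x,R)}y.
\end{equation}
The gradient bound follows from the first bound by testing with a cutoff
of $y^{-1/2}$ and using the Cauchy--Schwarz inequality. If
$\Delta y+V\cdot\nabla y+qy\geq-F$ on $B(x,2R)$, then
\begin{equation}\label{eq:sup}
 \sup_{B(x,R)}y\lesssim\avg_{B(x,2R)}|y|
 +\Bigl(\avg_{B(x,2R)}F^2\Bigr)^{1/2}.
\end{equation}

\subsection{The measure on horofunctions}

Fix $o\in X$. Let $\partial X$ be the compact space of horofunctions, the
locally uniform limits $\xi=\lim(d(\cdot,y_j)-d(o,y_j))$ with
$y_j\to\infty$. There is a nonzero finite measure $\nu$ on $\partial X$
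such that
\[
 dm_0=e^{-h\xi(x)}\,d\Vol(x)\,d\nu(\xi)
\]
is $\Gamma$-invariant (see \cite[Section~2]{LW}). It descends to
$\Omega=(X\times\partial X)/\Gamma$. Derivatives, distances and ball
averages on $\Omega$ are always taken in $x$, with $\xi$ fixed.

Each $\xi$ is $1$-Lipschitz and satisfies $\Delta\xi\leq2+\eps$ weakly.
Where it is differentiable, $v=\nabla\xi$ is a unit vector and
$\Phi_t(x)=\exp_x(-tv)$, $t\geq0$, is a ray. Along this ray $\xi$ remains
differentiable, $v$ is parallel, and $\xi\circ\Phi_t=\xi-t$. Moreover
$(\Phi_t)_*\Vol\leq e^{(2+\eps)t}\Vol$. This follows from Jacobian
comparison for $d(\cdot,y_j)$, whose gradients converge to $v$ almost
everywhere. Hence $(\Phi_t)_*m_0\leq e^{\eps t}m_0$, and differentiation at
$t=0$ gives
\begin{equation}\label{eq:transport}
 \int_\Omega\nabla_vG\,dm_0\geq-\eps\int_\Omega G\,dm_0.
\end{equation}
Here $G\geq0$ is any bounded function that is uniformly Lipschitz along
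the rays and for which $\nabla_vG=-\partial_t|_{0^+}G\circ\Phi_t$ exists
almost everywhere.

\subsection{Smoothing}

Let $P_t$ be the heat semigroup of $X$, and define
\[
 \beta=\int_0^\infty12e^{-12t}P_t\xi\,dt-\frac h{12},\qquad\ph=\xi-\beta.
\]
The number $12$ is chosen for the computation in Section~\ref{sec:form}.
The Ricci bound gives $|\nabla P_t\xi|\leq e^{3t}$ and
$|P_t\xi-\xi|\lesssim\sqrt t+t$. Consequently
\[
 \Delta\beta=h-12\ph,\qquad|\ph|+|\nabla\ph|+|\nabla\beta|\leq C.
\]
Thus $\beta\in W^{3,q}_{\rm loc}$ for all $q<\infty$, with bounds on its
derivatives that are uniform for each fixed $M$. The bounded function
$\ph$ satisfies $\Delta\ph\leq\eps+12\ph$, so $\ph\geq-\eps/12$ by
stochastic completeness. Hence
\begin{equation}\label{eq:mu}
 \mu:=\ph+\eps\quad\text{satisfies}\quad
 |\ph|+\eps\lesssim\mu,\qquad\Delta\mu\leq12\mu.
\end{equation}

Put
\[
 p=\nabla\beta,\quad\rho=|p|,\quad n=p/\rho,\quad
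 \sigma=\tfrac12(\rho^2-1),\quad u=\Hess\beta-g+p\otimes p,
\]
with $n=v$ where $p=0$. From now on $n$ denotes this unit vector. All
these fields descend to $\Omega$, and $\ph,\sigma,u$ vanish for a
hyperbolic metric. Since $v=p+\nabla\ph$ is a unit vector,
\begin{equation}\label{eq:eikonal}
 p\cdot\nabla\ph=-\sigma-\tfrac12|\nabla\ph|^2,\quad
 v\cdot\nabla\ph=-\sigma+\tfrac12|\nabla\ph|^2,\quad
 |\sigma|+|p-n|\lesssim|\nabla\ph|.
\end{equation}
We have $\nabla\sigma=u(p)-2\sigma p$ and $\tr u=h-2-12\ph+2\sigma$.
Substitution into the Bochner formula gives
\begin{equation}\label{eq:bochner}
 \Delta\sigma+2p\cdot\nabla\sigma-8\sigma+24\ph
 =2(h-2)+Z(p,p)+|u|^2-4\sigma^2+6|\nabla\ph|^2.
\end{equation}
Define
\[
 e=|u|^2+|\nabla\ph|^2+\ph^2+Z_2(p,p),\qquad
 \ell=\mu+|\nabla\ph|+|\nabla\sigma|+e.
\]

\begin{lemma}\label{lem:local}
For each fixed $R\geq1$,
\[
 \avg_{B(x,R)}\ell+\sup_{B(x,R)}\sigma_+\lesssim\inf_{B(x,R)}\mu.
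\]
\end{lemma}
\begin{proof}
Write $\iota$ for the infimum. Each estimate below holds on any fixed
multiple of the ball. By \eqref{eq:mu} and \eqref{eq:harnack}, the $L^2$
mean of $\mu$ and the mean of $|\nabla\ph|$ are $O(\iota)$, and hence so is
the mean of $|\sigma|$. Test \eqref{eq:bochner} against a cutoff with
bounded gradient and Laplacian, and move all derivatives off $\sigma$.
Since $\Div p$ is bounded, the mean of $|u|^2+Z_2(p,p)$ is $O(\iota)$.

Next, \eqref{eq:bochner} gives
$\Delta\sigma+2p\cdot\nabla\sigma-(8-4\sigma)\sigma\geq-C\mu$, so
$\sigma\leq C_1\iota$ by \eqref{eq:sup}. The function
$y=(C_1+1)\iota-\sigma+\mu$ satisfies $|\sigma|+\mu\lesssim y$. Since
$p\cdot\nabla\ph\leq-\sigma$, it also satisfies
$\Delta y+2p\cdot\nabla y\leq Cy$. Its mean is $O(\iota)$, so
\eqref{eq:harnack} bounds the mean of $|\nabla y|$, and therefore that of
$|\nabla\sigma|$.
\end{proof}

\subsection{The energy}

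The function $f(x)=\int e^{-h\beta}d\nu$ descends to $M$. Let $\E$ denote
expectation in $\xi$ for the probability measure
$\nu_x=f^{-1}e^{-h\beta}\nu$, and put
\[
 \zeta=\nabla\log f=-h\,\E p,\qquad T=\E[p\otimes p].
\]
Fix $0<\kappa\leq1$ and set
\[
 dm=f^\kappa e^{-h\beta}\,d\Vol\,d\nu=f^\kappa e^{h\ph}\,dm_0.
\]
Scale $\nu$ so that $m(\Omega)=1$. Unmarked integrals and the norm
$\|\cdot\|$ refer to $m$ and $L^2(m)$. With
$\Div_\beta Y=\Div Y-hp\cdot Y$, a partition of unity on $M$ gives
\begin{equation}\label{eq:div}
 \int(\Div_\beta Y+\kappa\zeta\cdot Y)=0.
\end{equation}
We write $\vartheta=\Div_\beta p=-12\ph-2h\sigma$. The energies are
\[
 \cE_0=\int e+(h-2),\qquad\cE=\cE_0+\|\zeta\|^2.
\]
We shall prove that $\cE=0$ for suitable $\kappa$ and all small $\eps$.
The weight $f^\kappa$ serves to produce a term $\kappa\|\zeta\|^2$ of the
right sign. That term makes the directions $n$ equidistribute.

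\begin{lemma}\label{lem:moments}
For each $k$, the tensors $\E[n^{\otimes k}]$ and $\E[p^{\otimes k}]$
differ from the $k$-th moment of the uniform probability measure on the
unit sphere by at most $C_k\sqrt\cE$ in $L^2(m)$.
\end{lemma}
\begin{proof}
Let $M_k$ be the trace-free part of $\E[p^{\otimes k}]$. By
\eqref{eq:eikonal} it suffices to show that $\|M_k\|^2\leq C_k\cE$ for
$k\geq1$. This holds for $M_1=-\zeta/h$. For any tensor field $V$,
\begin{equation}\label{eq:gradE}
 \nabla\E V=\E[\nabla V-hp\otimes V]-\zeta\otimes\E V.
\end{equation}
Use $\nabla p=g-p\otimes p+u$, and work up to errors
$O(\sqrt{\E e}+|\zeta|)$. The symmetric trace-free part of $\nabla M_k$ is
then $-(k+h)M_{k+1}$. Also, $\Div M_{k+1}$ is the expectation of a
symmetric trace-free $k$-tensor that depends equivariantly on $n$, so it
is a bounded multiple of $M_k$. Integrating $\nabla M_k\cdot M_{k+1}$ by
parts against $f^{1+\kappa}d\Vol$ gives
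$\|M_{k+1}\|^2\leq C_k(\|M_k\|^2+\cE)$.
\end{proof}

\section{Linear estimates and the good set}\label{sec:good}

Write $\overline V(x,\xi)=\avg_{B(x,1)}V$, and let $\mathcal S^R$ be the
$R$-neighborhood of a set $\mathcal S\subset\Omega$. The logarithm of the
density of $m$ is uniformly Lipschitz in $x$. Fubini's theorem and volume
comparison therefore give, for $V\geq0$ and $R\geq1$,
\begin{equation}\label{eq:fubini}
 \int_{\mathcal S}V\lesssim\int_{\mathcal S^1}\overline V,\qquad
 \int_{\mathcal S}\avg_{B(x,R)}V\leq e^{CR}\int_{\mathcal S^R}V.
\end{equation}

The energy is quadratic in $\ph$. Nevertheless it controls $\ph$ linearly
where $\ph$ is much larger than $\eps$.

\begin{lemma}\label{lem:tail}
For each $c_1>0$ and all sufficiently small $\eps$,
\[
 \int_{\{\overline\mu\geq c_1\sqrt\eps\}}\overline\mu\leq C(c_1)\,\cE.
\]
\end{lemma}
\begin{proof}
Let $y=(-\sigma-C_1\eps)_+$ with $C_1$ large. By \eqref{eq:bochner}, the
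lower bound for $\ph$, and Kato's inequality,
$\Delta y+2p\cdot\nabla y-8y\geq-Ce$. Integrating with \eqref{eq:div} gives
\[
 8\int y\leq C\cE+(h+2)\int p\cdot\nabla y-\kappa\int\zeta\cdot\nabla y
 \lesssim\cE.
\]
Here we used $\int p\cdot\nabla y=-\int y(\vartheta+\kappa\zeta\cdot p)$
and $y+|\nabla y|+|\vartheta|\lesssim\sqrt e$.

By Lemma~\ref{lem:local}, there is $c_2=c_2(c_1)>0$ such that
$\overline\mu(x)\geq c_1\sqrt\eps$ implies $\ph>\delta:=c_2\sqrt\eps$ on
$B(x,2)$. Apply \eqref{eq:transport} to $G=(\ph-\delta)_+f^\kappa$. By
\eqref{eq:eikonal}, this gives
$\int_{\{\ph>\delta\}}\sigma e^{-h\ph}\lesssim\cE$. Chebyshev's inequality
gives $\eps\,m\{\ph>\delta\}\leq c_2^{-2}\cE$. Together with the bound for
$\int y$, these imply
\[
 \int_{\{\ph>\delta\}}(|\sigma|+e+\eps)\leq C(c_1)\cE.
\]
Finally, testing \eqref{eq:bochner} against a cutoff as before gives
$\overline\mu(x)\lesssim\avg_{B(x,2)}(|\sigma|+e+\eps)$. Now use
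\eqref{eq:fubini}.
\end{proof}

From here to the end of Section~\ref{sec:form}, we fix $\kappa$ and
consider a sequence of manifolds satisfying \eqref{eq:standing}, with
$\eps\to0$ and $\cE>0$. The index is suppressed, and $o(\cdot)$ refers to
this sequence. Put $L=\sqrt{\log(1/\eps)}$. Then $L\to\infty$, while
$\eps^ce^{CL}\to0$ for all fixed $c,C>0$. We use three terms.
\begin{itemize}
\item A set $\mathcal S\subset\Omega$ is \emph{small} if
 $m(\mathcal S)\leq e^{CL}\cE$ for some fixed $C$.
\item A field $V$ is \emph{negligible} if $\|V\|^2=o(\cE)$.
\item A field $V$ is \emph{tame} if $\|V\|^2\lesssim\cE$ and
 $1_{\mathcal S}V$ is negligible for every small $\mathcal S$.
\end{itemize}
Define the good set and its cutoff by
\begin{gather*}
 \cG=\bigl\{\,\overline{e+\E e+|T-g/3|^2}\leq1/L\,\bigr\},\\
 \omega=\min\{1,\,d(\cdot,\Omega\setminus\cG)/L\},\qquad
 \chi=1-\omega,\qquad N=\{\chi>0\}.
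\end{gather*}
On $N^1$, the average of $e+\E e+|T-g/3|^2$ over the ball of radius $L+2$
is at least $e^{-CL}$. Hence $N^1$ is small, by \eqref{eq:fubini} and
Lemma~\ref{lem:moments}. Lemmas~\ref{lem:local} and~\ref{lem:tail} now give
\begin{equation}\label{eq:linear}
 \int_N\ell\lesssim\int_{N^1}\overline\mu
 \lesssim\cE+\sqrt\eps\,m(N^1)\lesssim\cE.
\end{equation}
It is important that the constant does not depend on $L$. Let $\cR$ denote
any quantity with
\[
 |\cR|\leq C\kappa\sqrt{\cE_0\cE}+o(\cE).
\]
Since $|\nabla\omega|\leq L^{-1}1_N$, we obtain
\begin{equation}\label{eq:flux}
 |W|\lesssim\min\{\ell,\sqrt e+h-2\}\quad\Longrightarrow\quad
 \int|W|\bigl(|\nabla\omega|+\kappa|\zeta|\bigr)=\cR.
\end{equation}

The next lemma disposes of all cubic terms.

\begin{lemma}\label{lem:tame}
Uniformly on $\cG$ we have $|\ph|=o(1)$ and $\rho\leq1+o(1)$. The fields
$1_\cG\ph$, $1_\cG\nabla\ph$ and $1_\cG\sigma$ are tame. If $V$ is tame,
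then $\E V$ is tame, and $VW$ is negligible whenever $|W|\leq C$ and
$\|W\|^2\lesssim\cE$.
\end{lemma}
\begin{proof}
Fix $(x,\xi)$ and let $\delta=\overline\mu(x)$. Lemma~\ref{lem:local}, the
Lipschitz bound for $\ph$, and volume comparison give
$|\ph|\lesssim\delta^{1/4}$ and $\sigma\lesssim\delta$ on $B(x,2)$. On
$\cG$ we have $\delta\leq\eps+L^{-1/2}$, which proves the first assertion.

The function $q=v\cdot\nabla\ph=1-v\cdot p$ has derivative
$-\Hess\beta(v,v)=O(1+|u|)$ in the direction $v$. Compare $q(y)$ with its
mean $(\ph(y)-\ph(\Phi_ry))/r$ along the ray, where
$r=\min\{1,\delta^{1/8}\}$. For almost every $y\in B(x,1)$ this gives
\[
 |\nabla\ph|^2(y)=2q+2\sigma\lesssim\delta^{1/8}+\int_0^r|u|(\Phi_ty)\,dt.
\]
Put $V=|\ph|+|\nabla\ph|$. Using the bound for $(\Phi_t)_*\Vol$, we obtain
\[
 \overline{V^4}\lesssim\overline\mu^{\,1/8}\avg_{B(x,2)}e.
\]
Split $\cG$ into $\cG_1=\cG\cap\{\overline\mu\leq\sqrt\eps\}$ and
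$\cG_2=\cG\setminus\cG_1$. The values of $\overline\mu$ at points within
distance one are comparable, by Lemma~\ref{lem:local}. Hence
\eqref{eq:fubini} and Lemma~\ref{lem:tail} give
\[
 \int_{\cG_1}V^4\lesssim\eps^{1/16}\cE,\qquad
 \int_{\cG_2}V^4=o(\cE),\qquad\int_{\cG_2}V\lesssim\cE.
\]
By H\"older's inequality, $\int_{\cG_2}V^2=o(\cE)$, and
$\int_{\cG_1\cap\mathcal S}V^2=o(\cE)$ for small $\mathcal S$. Thus
$1_\cG V$ is tame.

Now let $V$ be any tame field. If $\mathcal S$ is small, so is
$\mathcal S'=\{\E1_{\mathcal S}>1/L\}$, and
$\int_{\mathcal S}|\E V|^2\leq L^{-1}\|V\|^2+\int_{\mathcal S'}|V|^2$.
The last assertion holds because $\{|W|>1/L\}$ is small.
\end{proof}

\section{The Gauss curvature of the level sets}\label{sec:gauss}

Where $\rho>0$, let $\II$, $H$ and $K$ be the second fundamental form, mean
curvature and Gauss curvature of the level sets of $\beta$, with
$H=\Div n$. The goal of this section is the following form of the
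Gauss--Bonnet theorem.

\begin{proposition}\label{prop:GB}
For small $\eps$, the function $\rho$ has a positive lower bound, depending
on $M$, on a uniform neighborhood of $\cG$. Moreover
$\int\omega\rho K=\cR$.
\end{proposition}

Without an upper curvature bound we have no uniform lower bound for $\rho$,
so we first control the set where it is small. The positivity in the next
lemma is a variant of the transformation theorem of Cheeger--Jiang--Naber
(see \cite{CJN}; see also \cite{HP}). We include the argument because we
need the integral bound as well.

\begin{lemma}\label{lem:nondegenerate}
There is a universal $\delta>0$ with the following property. Let $Y^3$ be
complete and noncompact, with $\Ric\geq-\delta$. Let
$w\colon B(o,100)\to\mathbb R^3$ be $C^2$, with Gram matrix
$G=(\nabla w_i\cdot\nabla w_j)$ and $J=\det G$. Suppose that
$|\Delta w|\leq\delta$ and $\avg_{B(o,100)}|G-I|\leq\delta$. Then $J$ has a
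positive lower bound on $B(o,2)$ that depends only on $\sup|\Hess w|$, and
\[
 \int_{B(o,1)\cap\{J<1/2\}}J^{-1}\,d\Vol
 \lesssim\Vol\bigl(B(o,2)\cap\{J<1/2\}\bigr).
\]
\end{lemma}
\begin{proof}
Let $\Psi$ denote quantities that tend to zero with $\delta$. The harmonic
replacement of $w$ is $\Psi$-close to $w$, uniformly and in mean energy, so
it is an almost splitting map with three components. We use the following
consequences of Cheeger--Colding theory (see \cite{CC1}, \cite{Col},
\cite{CC2}, and \cite[Section~1.1]{CN}). This map is a
$\Psi$-Gromov--Hausdorff approximation from $B(o,20)$ to a Euclidean ball.
Every ball $B(y,2r)$, with $y\in B(o,2)$ and $r\leq4$, has almost Euclidean
volume. It carries a harmonic $\Psi r$-approximation $\mathbf x_{y,r}$ to
$B(0,2r)\subset\mathbb R^3$ whose Gram matrix is $\Psi$-close to $I$ in
mean. Finally, on balls converging to a Euclidean ball, bounded functions
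whose Laplacians tend uniformly to zero subconverge locally uniformly to a
harmonic function.

Fix a small $\theta$, then a small $\eta$, and finally $\delta$. Let $z$ be
a linear combination of the $w_i$ with unit coefficient vector, and let
$y\in B(o,2)$. We claim that for each $r=4\theta^k$, $k\geq0$, there is an
affine function $\alpha$ of slope $a\geq\theta^{k/2}$ with
\[
 \sup_{B(y,r)}|z-\alpha\circ\mathbf x_{y,r}|\leq\eta ra.
\]
For $k=0$, use the harmonic replacement. Suppose that the claim holds at
$r$, and rescale $B(y,r)$ to unit size. The function
$(z-\alpha\circ\mathbf x_{y,r})/(\eta ra)$ is bounded by one and has
Laplacian $O(\delta/\eta)$. On the half ball it is therefore $\Psi$-close
to a Euclidean harmonic function bounded by one. Use the first Taylor
polynomial of that function to correct $\alpha$. The maps
$\mathbf x_{y,r}$ and $\mathbf x_{y,\theta r}$ agree up to a rigid motion
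and an error $\Psi r$. We obtain an affine function of slope at least
$(1-C\eta)a$, with error at most $(C\theta^2\eta+\Psi)ra$ on
$B(y,\theta r)$. This proves the claim.

By Caccioppoli's inequality, for each $B=B(y,r)$ with $r\leq1$ there is
$a\gtrsim\sqrt r$ such that
$\avg_B\bigl||\nabla z|^2-a^2\bigr|\lesssim\eta a^2$. Hence
$|\nabla z|(y)\geq c\sqrt r-r\sup|\Hess w|$, which proves the first
assertion. Let $G_B=\avg_BG$. As $z$ is arbitrary, polarization gives
$\avg_B|G_B^{-1/2}GG_B^{-1/2}-I|\lesssim\eta$. Therefore
\begin{equation}\label{eq:oscillation}
 \Vol\{y'\in B:|J(y')/\det G_B-1|>1/10\}\lesssim\eta\Vol B.
\end{equation}

Put $E_k=\{J<2^{-k-1}\}\cap B(o,1+2^{-k})$, so that
$\Vol E_0\lesssim\delta$. We show inductively that
$\Vol E_{k+1}\leq\Vol E_k/16$. Let $y\in E_{k+1}$. The density of $E_k$ in
$B(y,r)$ tends to one as $r\to0$. It is less than $1/2$ at $r=2^{-k}/10$,
since $\Vol E_k\lesssim16^{-k}\delta$. Choose a ball $B$ centered at $y$
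where the density equals $1/2$. Then $J\geq2^{-k-1}$ on a definite
fraction of $5B$, so \eqref{eq:oscillation} for $5B$ gives
\[
 \Vol(E_{k+1}\cap5B)\lesssim\eta\Vol(E_k\cap B).
\]
For small $\eta$, the Vitali covering lemma completes the induction.
Summing $2^{k+2}\Vol E_k$ proves the integral bound.
\end{proof}

On $\{\rho>0\}$, let $\mathcal K$ be the vector field dual to the curvature
form of the plane bundle $n^\perp$. This form is closed, and the Gauss
equation gives
\begin{equation}\label{eq:euler}
 \begin{gathered}
 \mathcal K=(\det\II)\,n-\operatorname{adj}(\II)\nabla_nn
 -\bigl(g+Z-\tfrac12(\tr Z)g\bigr)n,\\
 \Div\mathcal K=0,\qquad\mathcal K\cdot n=K.
 \end{gathered}
\end{equation}

\begin{lemma}\label{lem:euler}
There is a universal $r_0>0$ such that the following holds for small $\eps$
and $(x,\xi)\in\cG$. On $B=B(x,r_0)$, $\rho$ has a positive lower bound
depending only on $M$. For Lipschitz functions $\eta,k$, with $\eta$
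supported in $B$,
\[
 \Bigl|\int_B\eta\,(\mathcal K+Z_1p)\cdot\nabla k\,d\Vol\Bigr|
 \lesssim\|\eta\|_{C^{0,1}}\Bigl(\int_BW|\nabla k|\,d\Vol
 +\sup_B|\nabla k|\int_{B(x,1)}(e+\E e)\,d\Vol\Bigr),
\]
where $W=|\ph|+|\nabla\ph|+|\nabla\sigma|+h-2$.
\end{lemma}
\begin{proof}
Let $B'=B(x,100r_0)$ and $\xi_1=\xi$. Subscripts refer to horofunctions
$\xi_1,\xi_2,\xi_3$. At a point $y$, the mean of
$|p_1\wedge p_2\wedge p_3|^2$ for $\nu_y\otimes\nu_y$ is
$2\operatorname{adj}(T)(p_1,p_1)$. Its average over $B'$ is $2/9+o(1)$. We
have $\nu_y=(1+O(r_0))\nu_x$ on $B'$, and $\nu_y$ is comparable to $\nu_x$
on $B(x,1)$. As the $p_j$ are bounded, Markov's inequality provides
$\xi_2,\xi_3$ with
\[
 \avg_{B'}|p_1\wedge p_2\wedge p_3|^2\geq\frac19,\qquad
 \mathcal I:=\sum_j\int_{B(x,1)}e_j\,d\Vol
 \lesssim\int_{B(x,1)}(e+\E e)\,d\Vol.
\]

Subtract constants so that $\beta_j(x)=0$. Direct differentiation gives
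\[
 \nabla\bigl(e^{\beta_i+\beta_j}(1-p_i\cdot p_j)\bigr)
 =-e^{\beta_i+\beta_j}\bigl(u_i(p_j)+u_j(p_i)\bigr).
\]
By the Poincar\'e inequality, the matrix $(p_i\cdot p_j)$ on $B'$ is the
sum of a constant matrix $G_0$, an error $O(r_0)$, and an error whose
square has integral $O(\mathcal I)=o(\Vol B')$. The eigenvalues of $G_0$
lie between universal positive constants. For small $r_0$,
Lemma~\ref{lem:nondegenerate} applies to
$G_0^{-1/2}(\beta_1,\beta_2,\beta_3)$ after rescaling by $r_0^{-1}$. It
gives the lower bound for $\rho$. With
$J=|p_1\wedge p_2\wedge p_3|^2/\det G_0$, it also gives, by Chebyshev's
inequality,
\begin{equation}\label{eq:degenerate}
 \int_{B\cap\{J<1/2\}}\Bigl(J^{-1}+\sum_j|\Hess\beta_j|^2\Bigr)d\Vol
 \lesssim\mathcal I.
\end{equation}

Let $\lambda$ be a cutoff function of $J$, equal to one for $J\leq1/4$ and
zero for $J\geq1/2$. Where $J\geq1/4$, the $p_j$ form a uniformly
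nondegenerate basis. There $\rho\gtrsim1$,
$|Z_2|\lesssim\sum_jZ_2(p_j,p_j)$, and
$|\II-g|_{n^\perp}|\lesssim\sqrt e$. Since
$\rho H=\Delta\beta-n\cdot\nabla\rho$ and
$|\nabla_nn|\leq|\nabla\rho|/\rho$, formula \eqref{eq:euler} gives
$|\mathcal K+Z_1p|\lesssim W+\sum_je_j$. This bounds the part of the
integral with the factor $1-\lambda$.

For the other part, apply Gram--Schmidt to $p_1,p_2$ to obtain an
orthonormal frame of $n^\perp$. Its connection form $\gamma$ satisfies
\[
 |\gamma|\lesssim\frac{|\Hess\beta_1|+|\Hess\beta_2|}{|p_1\wedge p_2|}
 \lesssim J^{-1/2}\sum_j|\Hess\beta_j|,
\]
and $\mathcal K$ is dual to $\pm d\gamma$. By Stokes' theorem,
\[
 \int_B\lambda\eta\,\mathcal K\cdot\nabla k\,d\Vol
 =\pm\int_Bd(\lambda\eta)\wedge dk\wedge\gamma.
\]
Since $|\nabla\lambda|\lesssim\sum_j|\Hess\beta_j|$, estimate
\eqref{eq:degenerate} bounds this by
$C\|\eta\|_{C^{0,1}}\mathcal I\sup_B|\nabla k|$. It bounds the term
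containing $\lambda Z_1p$ in the same way.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:GB}]
We have $\Div_\beta\mathcal K=-h\rho K$, so \eqref{eq:div} gives
\[
 h\int\omega\rho K=\int\mathcal K\cdot(\nabla\omega+\kappa\omega\zeta).
\]
Normalize the functions $x\mapsto(r_0/3-d(x,z))_+$ to a partition of unity
$\eta_z$ with $\int_X\eta_z(x)\,d\Vol(z)=1$. Whenever the support of
$\eta_z$ meets $\cG$, apply Lemma~\ref{lem:euler} with
$\eta=\eta_ze^{-h\beta}$ and $k=\omega f^\kappa$. Note that
$|\nabla k|\lesssim(L^{-1}+\kappa)f^\kappa$. Integrating in $(z,\xi)$ and
using \eqref{eq:fubini} and \eqref{eq:flux}, we obtain
\[
 \Bigl|\int(\mathcal K+Z_1p)\cdot(\nabla\omega+\kappa\omega\zeta)\Bigr|
 \lesssim\int W(|\nabla\omega|+\kappa|\zeta|)+(L^{-1}+\kappa)\cE_0=\cR.
\]
Since $\E p=-\zeta/h$, the contribution of $Z_1p$ is
$O(\eps\|\zeta\|^2+\eps\,m(N))=o(\cE)$.
\end{proof}

\section{The integral inequality}\label{sec:integral}

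We split $u$ and $\nabla\ph$ into components along and across $n$. Let $U$
be the trace-free part of $u|_{n^\perp}$, and put
\[
 a=u(n)^\perp,\qquad s=u(n,n)-2\sigma,\qquad t=s+2\ph,\qquad
 F=(\nabla\ph)^\perp.
\]
Then
\begin{equation}\label{eq:components}
 \begin{gathered}
 \nabla\rho=a+sn,\qquad\tr(u|_{n^\perp})=h-2-10\ph-t,\\
 \nabla\ph=F-\sigma n+O(|\nabla\ph|^2).
 \end{gathered}
\end{equation}
Define
\begin{align*}
 Q&=|U|^2+2|a|^2+\tfrac32t^2+32\sigma^2+138\ph^2+9|F|^2,\\
 P&=|F|^2+4\sigma^2+24\ph^2.
\end{align*}
We write $\simeq$ for equality up to $o(\cE)$. The constant $h-2$ is
negligible, since $(h-2)^2\leq\eps\cE$. Apply \eqref{eq:div} to
$\omega\ph^2p$, $\omega\sigma^2p$ and $\omega\ph\sigma p$. The terms
containing $\nabla\omega$ are $O(\cE/L)$, and the cubic terms are $o(\cE)$
by Lemma~\ref{lem:tame}. Using \eqref{eq:eikonal} and
$p\cdot\nabla\sigma=\rho^2s$, we get
\begin{equation}\label{eq:parts}
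 \int\omega\ph\sigma\simeq0,\qquad\int\omega\sigma s\simeq0,\qquad
 \int\omega\ph s\simeq\int\omega\sigma^2.
\end{equation}

\begin{proposition}\label{prop:integral}
There is a universal $c>0$ such that
\[
 \int\omega(Q-15P)
 +c\Bigl(\int\omega Z_2(p,p)+\int\chi e+(h-2)+\kappa\|\zeta\|^2\Bigr)
 \leq\cR.
\]
\end{proposition}
\begin{proof}
We first use the cutoff $\omega$. The Bochner formula and the traced Gauss
equation give, as in \cite{Ste},
\[
 \Delta\rho=n\cdot\nabla\Delta\beta+\frac{|a|^2}\rho
 +\frac\rho2\bigl(|\II|^2+H^2+\Sc-2K\bigr).
\]
Put $\tau=\rho(H-2)=\Delta\beta-s-2\rho$ and
\[
 \Sigma=\frac1\rho\Bigl(|a|^2+\frac12|U|^2+\frac34\tau^2\Bigr)
 +\frac\rho2\tr Z_2.
\]
The formula becomes $\Delta\rho=\Sigma-\rho K+3\tau-12n\cdot\nabla\ph$. Let
\[
 Y_0=\nabla\rho+(3+h)(\rho-1)p+18\ph p-3p.
\]
Using $2p\cdot\nabla\ph=1-\rho^2-|\nabla\ph|^2$, we obtain the exact
identity
\begin{equation}\label{eq:stern}
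 \begin{split}
 \Div_\beta Y_0={}&\Sigma-\rho K+3(h-2)\rho^2+3(\rho-1)^2-3|\nabla\ph|^2\\
 &+(\rho-1)(3s+12n\cdot\nabla\ph)
 +\bigl((3+h)(\rho-1)+18\ph\bigr)\vartheta.
 \end{split}
\end{equation}

On $\cG$, up to negligible fields, $\rho-1=\sigma$,
$\vartheta=-12\ph-4\sigma$ and $\tau=-(t+2\sigma+10\ph)$. Also
$1/\rho\geq1-o(1)$ there. By \eqref{eq:parts},
\[
 \int\omega\tau^2\simeq\int\omega(t^2+24\sigma^2+140\ph^2).
\]
Likewise, the terms after $3(h-2)\rho^2$ in \eqref{eq:stern} contribute
$-\int\omega(3|F|^2+32\sigma^2+216\ph^2)+o(\cE)$. Twice the sum of the
quadratic contributions is therefore at least the $\omega$-weighted
integral of
\[
 |U|^2+2|a|^2+\tfrac32t^2-28\sigma^2-222\ph^2-6|F|^2=Q-15P,
\]
up to $o(\cE)$. Next, $\rho\tr Z_2\gtrsim Z_2(p,p)$. The set
$N\cup\{\rho<1/2\}$ is small and $h-2\leq\eps$, so
$(h-2)\int\omega\rho^2\geq(h-2)/4-o(\cE)$.

The field $Y_0+3p$ satisfies the hypothesis of \eqref{eq:flux}. Indeed
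$|\nabla\rho|\lesssim\sqrt e$ everywhere,
$|\nabla\rho|\leq2|\nabla\sigma|$ where $\rho\geq1/2$, and $e\gtrsim1$
where $\rho<1/2$. Apply \eqref{eq:div} to $\omega Y_0$ and use
Proposition~\ref{prop:GB}. The result is
\begin{equation}\label{eq:goodpart}
 \int\omega(Q-15P)+c\int\omega Z_2(p,p)+c(h-2)
 \leq6\int p\cdot(\nabla\omega+\kappa\omega\zeta)+\cR.
\end{equation}

With the cutoff $\chi$ we use only Laplacian comparison. Choose a universal
$b_0>0$ with $b=b_0-h\ph\geq0$. Add \eqref{eq:transport} for
$G=\chi bf^\kappa$ to \eqref{eq:div} for $Y=\chi e^{-h\ph}p$. Since
$\Delta\beta-hv\cdot p-hv\cdot\nabla\ph=-12\ph$, this gives
\[
 \int e^{-h\ph}(p+bv)\cdot(\nabla\chi+\kappa\chi\zeta)
 \geq12\int\chi\ph e^{-h\ph}-C\eps\,m(N)\geq c\int\chi\mu-o(\cE).
\]
Here $e^{-h\ph}(p+bv)=(1+b_0)p+O(|\ph|+|\nabla\ph|)$. Furthermore,
\eqref{eq:fubini}, Lemma~\ref{lem:local} and \eqref{eq:linear} give
\[
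 \int\chi e\lesssim\int\overline{\chi e}
 \lesssim\int\chi\mu+\frac1L\int_{N^1}\overline\mu
 \leq\int\chi\mu+o(\cE).
\]
Using \eqref{eq:flux}, we conclude that
\begin{equation}\label{eq:badpart}
 c\int\chi e\leq6\int p\cdot(\nabla\chi+\kappa\chi\zeta)+\cR.
\end{equation}
Add \eqref{eq:goodpart} and \eqref{eq:badpart}. The gradients of the
cutoffs cancel, and $\int p\cdot\zeta=-\|\zeta\|^2/h$.
\end{proof}

\section{Positivity of the quadratic form}\label{sec:form}

The form $Q-15P$ is indefinite. We now use the fact that all horofunctions
at a point see the same curvature tensor.

\begin{proposition}\label{prop:form}
There is a universal $c>0$ such that
\[
 \int\omega(Q-15P)\geq c\int\omega Q-o(\cE).
\]
\end{proposition}

\subsection{The test tensor}

Let $\lambda$ be a cutoff function of $|T-g/3|$, equal to one on $[0,1/20]$
and zero on $[1/10,\infty)$. The set $\{\lambda<1\}$ is small. Define a
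Lipschitz symmetric tensor on $M$ by
\[
 S=\tfrac{15}2\,\lambda\,\E[\omega\ph\,p\otimes p]^\circ,
\]
where $\circ$ denotes the trace-free part. By Lemma~\ref{lem:tame}, $S$ is
tame and $\sup|S|=o(1)$. On the support of $S$ we have $T\geq g/5$, and
hence
\begin{equation}\label{eq:Z2}
 |Z_2|\lesssim Z_2\cdot T\leq\E e.
\end{equation}
By \eqref{eq:gradE}, the following holds up to a negligible field, with the
trace-free part taken in $i,j$:
\begin{equation}\label{eq:gradS}
 \nabla_kS_{ij}=\tfrac{15}2\E\Bigl[\omega\bigl((F_k-\sigma n_k)n_in_j
 +\ph(g_{ki}n_j+g_{kj}n_i-4n_in_jn_k)\bigr)\Bigr]^\circ.
\end{equation}
Indeed, the terms containing $\ph u$ or $\ph\zeta$ are negligible because
$\sup_\cG|\ph|=o(1)$, and the term containing $\nabla\omega$ has a factor
$1/L$. We have $|\nabla\lambda|\lesssim1_{\{\lambda<1\}}(1+\E|u|)$, so
Lemma~\ref{lem:tame} covers the other errors. In particular, $\nabla S$ is
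tame.

Decompose $\nabla S$ into its three irreducible parts. Let
$D_j=\nabla_iS_{ij}$, and let $\Xi$ be the totally symmetric trace-free
part of $\nabla S$. Using a local orientation, let $\Theta$ be the
symmetric part of $\epsilon_{mkl}\nabla_kS_{jl}$, which is trace-free. Then
\begin{equation}\label{eq:decomposition}
 \begin{gathered}
 \nabla_kS_{jl}-\nabla_lS_{jk}
 =\epsilon_{klm}\Theta_{mj}+\tfrac12(g_{jk}D_l-g_{jl}D_k),\\
 |\nabla S|^2=|\Xi|^2+\tfrac23|\Theta|^2+\tfrac35|D|^2.
 \end{gathered}
\end{equation}
Write $\psi=S(n,n)$, $\Xi_n=\Xi(n,n,n)$, and
$(n\times\Theta)_{kj}=\epsilon_{klm}n_l\Theta_{mj}$. Pairing the definition
of $S$ with $S$, and \eqref{eq:gradS} with $\Theta$ and $\Xi$, gives
\begin{equation}\label{eq:pairings}
 \begin{gathered}
 \int\omega\ph\psi\simeq\tfrac2{15}\|S\|^2,\qquad
 \int\omega F\cdot(n\times\Theta n)\simeq\tfrac2{15}\|\Theta\|^2,\\
 \int\omega\bigl(\Xi(F,n,n)-(\sigma+4\ph)\Xi_n\bigr)
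 \simeq\tfrac2{15}\|\Xi\|^2.
 \end{gathered}
\end{equation}

In dimension three, the curvature tensor differs from that of constant
curvature $-1$ by $O(|Z|)$. By \eqref{eq:Z2}, $\int|Z||S|^2=o(\cE)$, and
also $\int|\zeta||S||\nabla S|=o(\cE)$. Two integrations by parts therefore
give $\int\nabla_kS_{ij}\nabla_iS_{kj}\simeq\|D\|^2+3\|S\|^2$. In view of
\eqref{eq:decomposition}, this says that
\begin{equation}\label{eq:weitzenbock}
 \|\Xi\|^2\simeq3\|S\|^2+\tfrac13\|\Theta\|^2+\tfrac9{10}\|D\|^2.
\end{equation}
The same Bochner identity gives the spectral bound for
transverse-traceless tensors used in \cite{WZ}.

\subsection{Eliminating the curvature}

Define
\begin{align*}
 \Lambda_0={}&U\cdot(6S+2n\times\Theta)+a\cdot(-4Sn+2n\times\Theta n+D)\\
 &-(7t+46\ph+4\sigma)\psi+(t+10\ph)D\cdot n.
\end{align*}

\begin{lemma}\label{lem:codazzi}
We have $\int\omega(10P+\Lambda_0)\leq o(\cE)$.
\end{lemma}
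\begin{proof}
We evaluate $\int\omega\ph Z_1(p,p)$ in two ways. Since $v$ is parallel
along the rays,
\[
 \tfrac12\nabla_v|\nabla\ph|^2=-\Hess\beta(v,\nabla\ph)
 =-\Hess\beta(\nabla\ph,\nabla\ph)-\nabla\sigma\cdot\nabla\ph.
\]
Apply \eqref{eq:transport} to $G=\omega|\nabla\ph|^2f^\kappa$.
Lemma~\ref{lem:tame} gives
\[
 -\int\omega\nabla\sigma\cdot\nabla\ph\geq\int\omega|F|^2-o(\cE).
\]
Now multiply \eqref{eq:bochner} by $\omega\ph$ and integrate by parts.
Using $\sup_\cG|\ph|=o(1)$ and \eqref{eq:parts}, we obtain
\begin{equation}\label{eq:firstway}
 \int\omega\ph Z_1(p,p)
 \simeq\int\omega\bigl(-\nabla\sigma\cdot\nabla\ph+4\ph s+24\ph^2\bigr)
 \geq\int\omega P-o(\cE).
\end{equation}

For the second evaluation, consider
\[
 \mathcal C_{ijk}=(\nabla_i+p_i)u_{jk}-(\nabla_j+p_j)u_{ik}.
\]
The Ricci identity for $\nabla\beta$, and the expression of
three-dimensional curvature in terms of $\Ric$, give
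\[
 \mathcal C_{ijk}=(Z_1p)_jg_{ik}-(Z_1p)_ig_{jk}
 +p_j(Z_1)_{ik}-p_i(Z_1)_{jk}+O(|Z_2|).
\]
Pair this with $W_{ijk}=p_iS_{jk}+(Sp)_ig_{jk}$. The $Z_1$ terms give
$Sp\cdot Z_1p-\rho^2Z_1\cdot S$, and the $Z_2$ terms integrate to $o(\cE)$
by \eqref{eq:Z2}. Since $|Z_1|\lesssim\eps$, Lemma~\ref{lem:moments} yields
\begin{equation}\label{eq:secondway}
 \int\mathcal C\cdot W\simeq-\frac23\int Z_1\cdot S
 \simeq-5\int\omega\ph Z_1(p,p).
\end{equation}

On the other hand, \eqref{eq:div} gives
\[
 \int\mathcal C\cdot W=\int u_{jk}
 \bigl((h+1)p_i-\kappa\zeta_i-\nabla_i\bigr)(W_{ijk}-W_{jik}).
\]
Up to negligible fields, the tensor paired with $u_{jk}$ has the same
symmetric part as
\[
 3S_{jk}-8n_j(Sn)_k+4\psi g_{jk}
 +(\nabla_kS_{jl}-\nabla_lS_{jk})n_l+n_jD_k-(D\cdot n)g_{jk}.
\]
By \eqref{eq:decomposition}, its inner product with $u$ is
\begin{multline*}
 U\cdot(3S+n\times\Theta)+a\cdot\bigl(-2Sn+n\times\Theta n+\tfrac12D\bigr)\\
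 -u(n,n)\psi+\tfrac12(5\psi-D\cdot n)\tr(u|_{n^\perp}).
\end{multline*}
Insert $u(n,n)=t-2\ph+2\sigma$ and \eqref{eq:components}. We find
$2\int\mathcal C\cdot W\simeq\int\Lambda_0\simeq\int\omega\Lambda_0$, where
the last step uses the tameness of $S$ and $\nabla S$. Comparison with
\eqref{eq:firstway} and \eqref{eq:secondway} proves the lemma.
\end{proof}

\subsection{Completing the squares}

\begin{proof}[Proof of Proposition~\ref{prop:form}]
Put
\[
 \Lambda=\tfrac32\Lambda_0-207\ph\psi-12F\cdot(n\times\Theta n)
 -15\bigl(\Xi(F,n,n)-(\sigma+4\ph)\Xi_n\bigr).
\]
Lemma~\ref{lem:codazzi} and \eqref{eq:pairings} give
\[
 -15\int\omega P\geq\int\omega\Lambda
 +\tfrac{138}5\|S\|^2+\tfrac85\|\Theta\|^2+2\|\Xi\|^2-o(\cE).
\]
Replace one copy of $\|\Xi\|^2$ using \eqref{eq:weitzenbock}. Then
\begin{equation}\label{eq:gain}
 \begin{split}
 \int\omega(Q-15P)\geq{}&\int\omega(Q+\Lambda)-o(\cE)\\
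 &+\tfrac{153}5\|S\|^2+\tfrac{29}{15}\|\Theta\|^2
 +\tfrac9{10}\|D\|^2+\|\Xi\|^2.
 \end{split}
\end{equation}

At each point, $\Lambda$ is linear and $Q$ is diagonal in the six variables
$U,a,t,\sigma,\ph,F$. Let $-Q^*$ be the minimum of $Q+\Lambda$ over these
variables. A variable with weight $q$ in $Q$ and coefficient $l$ in
$\Lambda$ contributes $|l|^2/(4q)$ to $Q^*$. Here $l$ is first projected to
the space in which the variable lies. Thus $Q^*\geq0$ is a quadratic form
in $(S,\Theta,D,\Xi)$ whose coefficients are polynomials in $n$.

We compute its mean $\langle Q^*\rangle$ for $n$ uniform on the sphere.
Cross terms vanish, since $S,\Theta,D,\Xi$ lie in inequivalent irreducible
representations of $O(3)$. The means needed are
\begin{gather*}
 \langle\psi^2\rangle=\tfrac2{15}|S|^2,\qquad
 \langle|(Sn)^\perp|^2\rangle=\tfrac15|S|^2,\qquad
 \langle|(S|_{n^\perp})^\circ|^2\rangle=\tfrac25|S|^2,\\
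 \langle(D\cdot n)^2\rangle=\tfrac13|D|^2,\qquad
 \langle\Xi_n^2\rangle=\tfrac2{35}|\Xi|^2,\qquad
 \langle|\Xi(\cdot,n,n)^\perp|^2\rangle=\tfrac8{105}|\Xi|^2.
\end{gather*}
The first line also applies to $\Theta$, and the cross product with $n$ is
an isometry of $n^\perp$. The contributions to $\langle Q^*\rangle$ are as
follows.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{ccccccc}
\toprule
 &q&l&|S|^2&|\Theta|^2&|D|^2&|\Xi|^2\\
\midrule
U&1&9S+3n\times\Theta&\frac{81}{10}&\frac9{10}&&\\
a&2&-6Sn+3n\times\Theta n+\frac32D&\frac9{10}&\frac9{40}&\frac3{16}&\\
t&\frac32&-\frac{21}2\psi+\frac32D\cdot n&\frac{49}{20}&&\frac18&\\
\sigma&32&-6\psi+15\Xi_n&\frac3{80}&&&\frac{45}{448}\\
\ph&138&-276\psi+15D\cdot n+60\Xi_n
 &\frac{92}5&&\frac{25}{184}&\frac{60}{161}\\
F&9&-12n\times\Theta n-15\Xi(\cdot,n,n)&&\frac45&&\frac{10}{21}\\
\midrule
 &&\text{sum}&<30&\frac{77}{40}&<\frac12&<\frac{19}{20}\\
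\bottomrule
\end{array}
\]
Each sum is strictly smaller than the corresponding coefficient in
\eqref{eq:gain}; the closest case is
$\frac{29}{15}-\frac{77}{40}=\frac1{120}$.

The tensors $S,\Theta,D,\Xi$ are tame and do not depend on $\xi$. Hence
$\int Q^*\simeq\int\langle Q^*\rangle$, by Lemmas~\ref{lem:moments}
and~\ref{lem:tame}. For $0<c<1$ we have the pointwise inequality
\[
 \omega(Q+\Lambda)\geq c\,\omega Q-\frac{Q^*}{1-c}.
\]
Taking $c=1/1000$ and inserting this in \eqref{eq:gain} proves the
proposition.
\end{proof}

\section{The entropy bound and rigidity}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\kappa$, and suppose that there is a sequence of manifolds satisfying
\eqref{eq:standing} with $\eps\to0$ and $\cE>0$. By \eqref{eq:components}
and Lemma~\ref{lem:tame},
\[
 \int\omega\bigl(|u|^2+|\nabla\ph|^2+\ph^2\bigr)
 \lesssim\int\omega Q+o(\cE).
\]
Propositions~\ref{prop:integral} and~\ref{prop:form} therefore give
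\[
 c\,\cE_0+c\kappa\|\zeta\|^2\leq C\kappa\sqrt{\cE_0\cE}+o(\cE)
 \leq\frac c2\,\cE_0+C'\kappa^2\cE+o(\cE).
\]
Hence $c\kappa/2\leq C'\kappa^2+o(1)$. The constants $c$ and $C'$ do not
depend on $\kappa$, so this is impossible when $\kappa<c/(2C')$. Fix such a
$\kappa$. Then there is $\eps_0>0$ such that \eqref{eq:standing} with
$\eps=\eps_0$ forces $\cE=0$.

Now let $(M,g)$ satisfy the hypotheses of the theorem, with $h(g)\geq2$.
Then $\cE=0$, so $h(g)=2$. This proves the inequality. Moreover, for almost
every $\xi$ we have $|p|=1$ and $\Hess\beta=g-p\otimes p$. Thus
\[
 \Ric(p)=\Div\Hess\beta-\nabla\Delta\beta=-2p.
\]
By Lemma~\ref{lem:moments}, $T=g/3$, so these vectors $p$ span each tangent
space. Hence $\Ric=-2g$, and in dimension three this means that $g$ is
hyperbolic. Conversely, hyperbolic metrics have entropy $2$.
\end{proof}

Corollary~\ref{cor:negative} follows because $\sec_g\geq-1-\eps_0/2$
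implies $\Ric_g\geq-(2+\eps_0)g$.

\section{A noncompact counterexample}\label{sec:example}

The averaging in Section~\ref{sec:form} cannot be avoided. We construct a
perturbation of hyperbolic space adapted to a single horofunction.

\begin{proof}[Proof of Proposition~\ref{prop:example}]
On $\mathbb R\times(\mathbb R/2\pi\mathbb Z)^2$, consider
\[
 g=dr^2+e^{2r}\bigl(e^{2(w-b)}dx^2+e^{2b}dy^2\bigr),
\]
where $w$ and $b$ depend on $(r,x)$. Let a prime denote $\partial_r$, and
let $K$ be the Gauss curvature of the tori $\{r=\mathrm{const}\}$. Then
\begin{gather*}
 \Sc+6=2K-2w''-6w'-\tfrac32w'^2-\tfrac12(w'-2b')^2,\\
 K=-e^{-2r-2w+2b}\bigl(b_{xx}+2b_x^2-w_xb_x\bigr).
\end{gather*}
Choose $w_1\in C_c^\infty(0,\infty)$ and a positive integer $k$, and put
$b_1=k^{-2}e^{2r}(w_1''+3w_1')$. For small $s$, set
\[
 w=sw_1\cos kx+s^2w_2,\qquad
 b=sb_1\cos kx+s^2\bigl(b_2\cos2kx+\tfrac12w_2\bigr),
\]
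with functions $w_2(r)$ and $b_2(r)$ to be chosen.

The terms of order $s$ in $\Sc+6$ cancel. A compactly supported $b_2$
removes the term $s^2\cos2kx$. The mean of $K$ at order $s^2$ is determined
by $\int Ke^w\,dx=0$. We obtain
\begin{gather*}
 \Sc+6=s^2(q-2w_2''-6w_2')+O(s^3),\\
 q=-w_1(w_1''+3w_1')-\tfrac34w_1'^2-\tfrac14(w_1'-2b_1')^2.
\end{gather*}
Write $w_1'=e^{-r}z$. Integration by parts gives
\[
 \int q\,dr=\int(w_1'b_1'-b_1'^2)\,dr
 =k^{-2}\int(2z^2-z'^2)\,dr+O(k^{-4}).
\]
Take $w_1$ to be $e^{-r}$ times a slowly varying bump function, and then
take $k$ large. This makes $\gamma=\frac16\int q\,dr$ positive.

Let $w_2$ solve $2w_2''+6w_2'=q$ and vanish for $r\leq0$. It converges to
$\gamma$ at the rate $e^{-3r}$. For large $R_0$, modify it on
$[R_0-2,R_0-1]$ so that it equals $\gamma$ afterwards. Then
\[
 \Sc\geq-6-Cs^2e^{-3R_0}-C(R_0)s^3,\qquad|\sec+1|\leq C(R_0)s.
\]
Choose $R_1\in[R_0,R_0+1]$ so that $j=e^{R_1+s^2\gamma/2}$ is an integer.
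The map
\[
 (r,x,y)\longmapsto(r-R_1,jx,jy)
\]
is a local isometry from a neighborhood of $\{r=R_1\}$ to a neighborhood of
$\{r=0\}$. Use its iterates to repeat the block $0\leq r\leq R_1$ for all
$r\geq0$, and keep the hyperbolic cusp for $r\leq0$.

The resulting metric is complete and satisfies the same curvature bounds.
Each block has $j^2$ times the volume of the preceding one. Balls in this
manifold, and hence in its universal cover $\mathbb R^3$, therefore grow at
exponential rate at least $2+s^2\gamma/R_1$. Choose first $R_0$ large and
then $s$ small. The rescaling that restores $\Sc\geq-6$ lowers the rate by
at most $Cs^2e^{-3R_0}+C(R_0)s^3$, which is less than $s^2\gamma/R_1$.
\end{proof}

\begin{thebibliography}{CRX}
\bibitem[AST]{AST} I. Agol, P. Storm, and W. Thurston,
\emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds},
J. Amer. Math. Soc. 20 (2007), 1053--1077.
\bibitem[BCG]{BCG} G. Besson, G. Courtois, and S. Gallot,
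\emph{Entropies et rigidit\'es des espaces localement sym\'etriques de
courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.
\bibitem[Bra]{Bray} H. Bray, \emph{The Penrose inequality in general
relativity and volume comparison theorems involving scalar curvature},
Ph.D. thesis, Stanford University, 1997.
\bibitem[CC1]{CC1} J. Cheeger and T. Colding, \emph{Lower bounds on Ricci
curvature and the almost rigidity of warped products},
Ann. of Math. 144 (1996), 189--237.
\bibitem[CC2]{CC2} J. Cheeger and T. Colding, \emph{On the structure of
spaces with Ricci curvature bounded below. I, III}, J. Differential Geom.
46 (1997), 406--480; 54 (2000), 37--74.
\bibitem[CJN]{CJN} J. Cheeger, W. Jiang, and A. Naber,
\emph{Rectifiability of singular sets of noncollapsed limit spaces with
Ricci curvature bounded below}, Ann. of Math. 193 (2021), 407--538.
\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein
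manifolds and the codimension 4 conjecture},
Ann. of Math. 182 (2015), 1093--1165.
\bibitem[CRX]{CRX} L. Chen, X. Rong, and S. Xu, \emph{Quantitative volume
space form rigidity under lower Ricci curvature bound I},
J. Differential Geom. 113 (2019), 227--272.
\bibitem[Col]{Col} T. Colding, \emph{Ricci curvature and volume
convergence}, Ann. of Math. 145 (1997), 477--501.
\bibitem[Dav]{Dav} H. Davaux, \emph{An optimal inequality between scalar
curvature and spectrum of the Laplacian}, Math. Ann. 327 (2003), 271--292.
\bibitem[HP]{HP} S. Honda and Y. Peng, \emph{A note on the topological
stability theorem from RCD spaces to Riemannian manifolds},
Manuscripta Math. 172 (2023).
\bibitem[KSX]{KSX} D. Kazaras, A. Song, and K. Xu, \emph{Scalar curvature
and volume entropy of hyperbolic 3-manifolds}, arXiv:2312.00138.
\bibitem[Kni]{Kni} G. Knieper, \emph{Spherical means on compact Riemannian
manifolds of negative curvature}, Differential Geom. Appl. 4 (1994),
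361--390.
\bibitem[LW]{LW} F. Ledrappier and X. Wang, \emph{An integral formula for
the volume entropy with applications to rigidity},
J. Differential Geom. 85 (2010), 461--477.
\bibitem[Man]{Man} A. Manning, \emph{Topological entropy for geodesic
flows}, Ann. of Math. 110 (1979), 567--573.
\bibitem[MW]{MW} O. Munteanu and J. Wang, \emph{Bottom spectrum of
three-dimensional manifolds with scalar curvature lower bound},
J. Funct. Anal. 287 (2024).
\bibitem[SC]{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on
Riemannian manifolds}, J. Differential Geom. 36 (1992), 417--450.
\bibitem[Ste]{Ste} D. Stern, \emph{Scalar curvature and harmonic maps to
$S^1$}, J. Differential Geom. 122 (2022), 259--269.
\bibitem[WZ]{WZ} X. Wang and B. Zhu, \emph{Volume entropy and scalar
curvature near a hyperbolic metric}, arXiv:2610.06466.
\end{thebibliography}
\end{document}
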